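\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\adeg}{\widehat{\deg}\,}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Effective Mordell for Atkin-Lehner Quotients]
{An Effective Mordell Theorem for Atkin-Lehner Quotients of Shimura Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
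\keywords{Shimura curves, Atkin-Lehner involutions, rational points,
Heegner points, Vojta's inequality}
\subjclass[2020]{11G18, 11G30, 11G50, 14G05, 14G40}

\begin{abstract}
We bound the height of every rational point on a large class of
Atkin-Lehner quotients of Shimura curves over $\Q$ by a fixed, effectively
computable power of the discriminant. The class contains infinitely many
quotients by the full Atkin-Lehner group. For each large even $r$ it contains
the quotient by the main involution for most discriminants with $r$ prime
factors. These curves have points everywhere locally, and every factor of
their jacobians has odd functional equation. The proof is a form of Vojta's
inequality in which the smaller point may be a Heegner point.
\end{abstract}
\maketitle

In \cite{JL} Jordan and Livn\'e used $p$-adic uniformization to find the local
points on Atkin-Lehner quotients of Shimura curves of discriminant $pq$. By the
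criterion of Poonen and Stoll \cite{PSt}, infinitely many of these quotients
turned out to have odd jacobians. Behind such local questions lies the problem
of finding the \emph{rational} points on Atkin-Lehner quotients. This problem
governs the abelian surfaces over $\Q$ with potential quaternionic
multiplication; see \cite{BFGR}.

Let $B$ be an indefinite rational quaternion division algebra whose
discriminant $D$ has $r$ prime factors. Let $V/\Q$ be the Shimura curve of a
maximal order of $B$, and let $H$ be a subgroup of the Atkin-Lehner group
$W=\{w_d: d\mid D\}$. When $w_D\notin H$ one can attack $(V/H)(\Q)$ by local
obstructions and descent \cite{JL}, \cite{RSY}, or through a quotient of rank
zero of the jacobian, as Parent and Yafaev \cite{PY} and Gillibert \cite{Gi}
do. The case $w_D\in H$ is harder. Then $V/H$ has points over every completion
of $\Q$ by a theorem of Clark \cite{Cl}. Moreover every newform in its jacobian
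has odd functional equation, so no quotient of the jacobian is expected to have
rank less than its dimension. Individual curves of small genus have been
treated \cite{PS}, and in this range of ranks quadratic Chabauty can prove
finiteness \cite{DL}, but neither gives a bound for the height in an infinite
family.

Suppose that $V$ has genus $g\ge2$. For $Q\in V(\Qb)$ let $|Q|^2$ be the
N\'eron-Tate height of $Q-K_V/(2g-2)$, where $K_V$ is the canonical class. Put
$\varpi=\prod_{p\mid D}(1-1/p)$. Our main result is the following.

\begin{theorem}\label{main}
There is an effectively computable absolute constant $c$ with the following
property. Let $\ell\equiv3\bmod4$ be a prime with $7\le\ell\le D^{1/30}$ such
that every prime factor of $D$ splits in $K=\Q(\sqrt{-\ell})$, and let $h$ be
the class number of $K$. Suppose that
\begin{equation}\label{hyp}
[W:H]\,\varpi^{2}\ge ch\qquad\text{or}\qquad \varpi^{-2}\ge ch .
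\end{equation}
Then every $Q\in V(\Qb)$ whose image in $V/H$ is rational over $\Q$ satisfies
$|Q|\le D^{c}$.
\end{theorem}

Such a $Q$ has degree at most $\#H$, so the theorem reduces the determination
of $(V/H)(\Q)$ to a finite search. There is no hypothesis on Mordell-Weil
ranks or Shafarevich-Tate groups. At the end of Section 3 we deduce:

\begin{corollary}\label{cor}
{\rm 1.} There is an integer $D_0$, a product of distinct primes congruent to
$1$, $2$ or $4$ modulo $7$, with the following property. If $D_0\mid D$ and all
prime factors of $D$ lie in these classes, then the bound of Theorem \ref{main}
holds for every $H$, including $H=W$.\\
{\rm 2.} Let $r$ be even and sufficiently large. For all but a proportion
$\exp(-(4/3)^r)$ of the discriminants with $r$ prime factors, the bound holds
for every $H$ of order at most $8$, in particular for $V/w_D$.\\
{\rm 3.} For $D$ as in {\rm (1)} or {\rm (2)}, the bound holds for the moduli
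point of every abelian surface over $\Q$ whose geometric endomorphism ring is a
maximal order of $B$.
\end{corollary}

We do not prove that the rational points are CM points, as is expected for
large $D$. Also, (\ref{hyp}) excludes discriminants with few prime factors,
such as $D=pq$.

The idea of the proof is as follows. By the theorems of Gross-Zagier and
Kolyvagin-Logachev, a rational point of $V/H$ is parallel to the trace of a
Heegner point of $X_0(D)$ in every Hecke eigenspace where that trace is
nonzero. The same input is used for quadratic Chabauty in \cite{DL}. Vojta's
inequality \cite{Vo2} forbids two parallel points of very different heights,
but only if the smaller one is high enough. The explicit form in \cite{YYZ}
needs height about $g^{14/3}\omega^2$, where $\omega$ is the admissible
canonical bundle, and Heegner points have height only about $\omega^2/g$. In
Section 1 we close this gap by making one auxiliary section vanish at many
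pairs of points. Starting from one known point, and exploiting its conjugates,
goes back to Bombieri's Thue-Siegel principle \cite{Bo}, \cite{BPV}. The use of
admissible metrics in Vojta's method follows \cite{YYZ}. Garcia-Fritz and
Pasten \cite{GP} combine automorphisms with Mumford's gap principle to get
height bounds when the automorphism group is large compared with the rank,
which is not the situation here.

Proofs of the conjectures of Vojta and Bombieri-Lang have very recently been
announced by Alp\"oge. According to \cite[\S1.4]{Tu}, the announcement gives
statements and omits the proofs. Nothing below depends on it.

\section{Vojta's inequality at points of small height}

In this section everything is defined over a number field $F$, which we enlarge
freely. Sums over places $v$ carry the weights $[F_v:\Q_v]/[F:\Q]$, and heights,
arithmetic degrees and arithmetic intersection numbers are divided by $[F:\Q]$.
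Line bundles are integrable adelic line bundles with rational coefficients,
written additively. We use three standard facts \cite{Zh2}, \cite{YZ}.
\begin{itemize}
\item Arithmetic intersection numbers of nef bundles are nonnegative.
\item (Hodge index.) A bundle $\cY$ of degree $0$ on a curve has $\cY^2\le0$.
If its curvature vanishes at all places and its class in the jacobian is $x$,
then $\cY^2=-|x|^2$. This normalizes the N\'eron-Tate pairing
$\pair{\ }{\ }$.
\item (Hilbert-Samuel.) Let $\cL$ be nef and geometrically ample on a variety of
dimension $d$. Then the arithmetic Euler characteristic of $H^0(n\cL)$ for the
supremum norms, and the logarithm of the number of sections of norm at most
$1$, are both $n^{d+1}\cL^{d+1}/(d+1)!+o(n^{d+1})$.
\end{itemize}

Let $X$ be a curve of genus $g\ge2$ with jacobian $J$. Embed $X$ in $J$ by
$\iota(x)=x-\xi$, where $(2g-2)\xi=K_X$; we omit $\iota$ inside heights. Let
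$\Theta$ be a symmetric theta bundle with its canonical metric, so that
$h_\Theta(x)=|x|^2/2$. Then $\cB=\iota^*\Theta$ is nef of degree $g$, and
$\mu_v=c_1(\cB)_v/g$ is the admissible measure of Arakelov and Zhang
\cite{Zh1}, \cite{Yu}. Give $\cO(x)$ and the canonical bundle $\omega$ their
admissible metrics, and put $G_v(x,y)=\log\|1_x\|_v(y)$. The function
$G_v(x,\cdot)$ has mean $0$ for $\mu_v$, so $\sup G_v\ge0$. Put
$\omega_0=\omega/(2g-2)$. The Hodge index theorem for $\cO(x)-\omega_0$ and the
adjunction formula give
\begin{equation}\label{adj}
\begin{gathered}
|x|^2=\frac{g}{g-1}\,h_\omega(x)-\omega_0^2,\\
h_{\cO(x)}(y)=\frac{|x|^2+|y|^2}{2g}-\pair xy-\frac{g-1}{g}\,\omega_0^2 .
\end{gathered}
\end{equation}
The bundles $\cB$ and $g\omega_0$ differ by a constant, which the first formula
determines. It follows that $\cB^2=g(g-1)\omega_0^2\le\omega^2/2$.

Let $\phi:Y\to J$ be a morphism from a curve and let $P\in Y(F)$. A
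\emph{system of discs} at $P$ consists of analytic maps $\psi_v$ from the open
unit disc over $\C_v$ to $Y$, one for each place, with $\psi_v(0)=P$ and
$\psi_v'(0)\ne0$. We require $|dz(\psi_v'(0))|_v=1$ for almost all $v$, where
$dz$ is a nonzero cotangent vector at $P$. The \emph{cost} of the system is
$$
-\sum_v\log|dz(\psi_v'(0))|_v ,
$$
which does not depend on $dz$.

At a finite place, an analytic map from an open polydisc to an abelian variety
lands in a translate of the formal group. So the pull-back of a canonically
metrized bundle has a frame of constant norm. At an infinite place, lift
$\phi\circ\psi_v-\phi(P)$ to a map $\tilde\psi_v$ into the tangent space of $J$
with $\tilde\psi_v(0)=0$. Then the pull-back of $\Theta$ has a frame of norm
$\exp(-N(\tilde\psi_v))$, where $N$ is $\pi/2$ times the Riemann form. The
\emph{size} of the system is the supremum of $N(\tilde\psi_v)$ over the disc and
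over all infinite $v$.

We call $X$ \emph{$\vartheta$-bounded} if $g$, $\omega^2$ and $\sum_v\sup G_v$
are at most $\vartheta$, and every $Q\in X(\Qb)$ has a system of discs of cost
at most $h_\omega(Q)+\vartheta$ and of size at most $\vartheta$ for $\iota$.

\begin{theorem}\label{vojta}
Let $X$ be $\vartheta$-bounded. Let $C$ be a curve of genus $g_C$ and let $\phi$
be a nonzero rational multiple of a nonconstant morphism $C\to J$. Put
$\cA=\phi^*\Theta$ and $\delta=\deg\cA$. Let $\Sigma\subset(C\times X)(\Qb)$ be a
set of $M$ points with $k\le g$ distinct second coordinates. Assume that for
each of the two projections all nonempty fibers of $\Sigma$ have the same
cardinality. Let $e,u,m,\gamma,R$ be positive numbers such that $\cA^2\le e$
and, for every $(P,Q)\in\Sigma$:
\begin{itemize}
\item $|Q|=R$ and $\pair{\phi P}{Q}\ge\gamma R$;
\item $|\phi P|^2\le m$, and $P$ has a system of discs of cost at most $u$ and
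size at most $m$.
\end{itemize}
Suppose that
\begin{equation}\label{three}
g\gamma^2\ge10^2m,\qquad k\delta\gamma^2\ge10^3e,\qquad
gM\gamma^4\ge10^5ue ,
\end{equation}
and that $g_C$, $M$, $\delta^{\pm1}$, $e^{\pm1}$, $\gamma^{\pm1}$ are at most
$\vartheta$. Then $R\le\vartheta^{c_1}$ for an effectively computable absolute
constant $c_1$.
\end{theorem}

The point is that $\vartheta$ does not occur in (\ref{three}).

\begin{proof}
Suppose $R>\vartheta^{c_1}$ with $c_1$ large. Write $O^*(x)$ for a quantity
bounded by $x$ times a fixed power of $\vartheta$ not depending on $c_1$. Put
$$
\kappa=\frac{g\gamma}{2R},\qquad \eta=\frac{16e}{g\delta\gamma^2},\qquad
t=(2g-1-\eta)\kappa^2 .
$$
Then $\eta<1$ by (\ref{three}), and $\eta^{-1}=O^*(1)$. Any term $O^*(\kappa)$ is
smaller than any fixed negative power of $\vartheta$ once $c_1$ is large. Our
final inequalities have room to spare, so after an arbitrarily small change we
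may assume that $\kappa$ and $\eta$ are rational. The integer $n$ will be
sufficiently divisible and will tend to infinity with everything else fixed.

\medskip\noindent\emph{Step 1: a small section.}
On $C\times X$ write $\cA$, $\cB$ for the pull-backs of these bundles; the
symbols $\cA^2$, $\cB^2$ still denote numbers computed on $C$ and $X$. Let $\cP$
be the pull-back of the canonically metrized Poincar\'e bundle, with height
$\pair{\phi z}{x}$ at $(z,x)$.

The Deligne pairing of $\cP$ with itself along the fibers $\{z\}\times X$ is
$-2\cA$. Indeed, the corresponding pairing for $J\times X\to J$ is a bundle on
$J$ whose pull-back by $[2]$ is isometric to four times itself, and whose height
at $x$ is $-|x|^2$. So it is $-2\Theta$. Hence $\cP$ has geometric
self-intersection $-2\delta$, and
$$
\cA\cdot\cP\cdot\cP=-2\cA^2,\qquad \cA\cdot\cA\cdot\cB=g\cA^2,\qquad
\cA\cdot\cA\cdot\cP=\cA\cdot\cA\cdot\cA=0 .
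$$
Since $\cA$, $\cB$ and $\cA+\cB\pm\cP$ are nef, every triple product of
$\cA,\cB,\cP$ is at most $(\cA+\cB)^3=3g\cA^2+3\delta\cB^2=O^*(1)$ in absolute
value. The bundle
$$
\cL=\cA-\kappa\cP+2\kappa^2\cB
$$
is the pull-back under a finite map of an ample symmetric bundle on $J\times J$
with its canonical metric. So it is nef and geometrically ample. Its geometric
self-intersection is $2(2g-1)\delta\kappa^2$, and
\begin{equation}\label{cube}
\cL^3=6(g-1)\kappa^2\cA^2+O^*(\kappa^3).
\end{equation}

By Zhang's inequality for the essential minimum \cite{Zh2} there is a point
$x_0\in X(\Qb)$ with $|x_0|^2\le2\cB^2/g+1=O^*(1)$. The restriction $\cL_0$ of
$\cL$ to $C\times\{x_0\}$ is nef of degree $\delta$. Using the nefness of
$\cA+\cB\pm\cP$ again, we get $\cL_0^2=\cA^2+O^*(\kappa)$.

Let $U_j\subset H^0(n\cL)$ be the space of sections vanishing to order at least
$j$ along $C\times\{x_0\}$. On a fiber $\{z\}\times X$ the curvature of $n\cL$
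is $2g\kappa^2n\,\mu_v$. So on a fiber where $s$ is not identically zero,
$\log\|s\|_v$ is its mean value plus a sum of $2g\kappa^2n$ functions
$G_v(x,\cdot)$, one for each zero $x$. For $s\in U_j$ this gives
\begin{equation}\label{divide}
\log\sup\|s/1_{x_0}^{\,j}\|_v\le\log\sup\|s\|_v+2g\kappa^2n\sup G_v .
\end{equation}

Replace the supremum norms on $U_0$ by those of a hermitian lattice. This
changes logarithms of norms by $O(\log n)$ in total, and makes the arithmetic
degree $\adeg$ additive along the filtration. Division by $1_{x_0}^{\,j}$ and
restriction embed $U_j/U_{j+1}$ in $H^0(n\cL_0)\otimes\omega_{x_0}^{\otimes j}$,
with norms controlled by (\ref{divide}). By Minkowski's theorem and the
Hilbert-Samuel formula for the number of small sections, every subspace of
$H^0(n\cL_0)$ has degree at most $n^2\cL_0^2/2+o(n^2)$. Therefore, uniformly for
$j<nt$,
$$
\adeg(U_j/U_{j+1})\le n^2\bigl(\cA^2/2+O^*(\kappa)\bigr)+o(n^2).
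$$
Subtract these $nt$ terms from $\adeg U_0=n^3\cL^3/6+o(n^3)$ and use
(\ref{cube}). For large $n$ we find
$$
\adeg U_{nt}\ge-n^3\kappa^2\Bigl(\frac{1-\eta}{2}\cA^2+O^*(\kappa)\Bigr)-o(n^3)
\ge-\tfrac34n^3\kappa^2e .
$$
In the same way $\dim U_{nt}\ge n^2\kappa^2\delta\eta-O(n)$. Choose
$s\in U_{nt}$ by Minkowski's theorem and apply (\ref{divide}). We obtain a
nonzero section $\sigma=s/1_{x_0}^{\,nt}$ of $n\cM$, where
$\cM=\cL-t\,\cO(x_0)$, such that
\begin{equation}\label{small}
\sum_v\log\sup\|\sigma\|_v\le\frac{ne}{\delta\eta}=\frac{ng\gamma^2}{16}.
\end{equation}

\medskip\noindent\emph{Step 2: $\sigma$ vanishes to high order on $\Sigma$.}
Fix $(P,Q)\in\Sigma$ and local parameters $z_1$ at $P$ and $z_2$ at $Q$. Give
them the weights $u_1=u$ and $u_2=2R^2$. By (\ref{adj}), $Q$ has a system of
discs of cost at most $u_2$ and size at most $\vartheta$. For an effective
divisor $Z$ let $\tau(Z)$ be the least weight of a monomial in a local equation
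of $Z$ at $(P,Q)$. This is additive in $Z$. From (\ref{adj}) and
$\kappa R=O^*(1)$ we get
\begin{align*}
h_\cM(P,Q)&=\tfrac12|\phi P|^2-\kappa\pair{\phi P}{Q}
+\frac{1+\eta}{2g}\kappa^2R^2+O^*(\kappa)\\
&\le\frac m2-\frac{g\gamma^2}{4}+O^*(\kappa).
\end{align*}

Let $z_1^iz_2^j$ be a monomial of least weight in $\sigma$. No other monomial of
$\sigma$ divides it. So its coefficient is a nonzero element $\sigma_{ij}$ of the
fiber of $n\cM$ at $(P,Q)$ which depends only on $dz_1$ and $dz_2$.

Let $\psi_{1,v}$ and $\psi_{2,v}$ be the discs at $P$ and $Q$. The bundle
$\cO(x_0)-\cB/g$ has curvature zero. Hence, up to constant factors in the
metrics, $\cM$ is the pull-back of a canonically metrized bundle on $J\times J$.
On the product of the two discs $n\cM$ therefore has a frame of constant norm
if $v$ is finite. If $v$ is infinite it has a frame of norm $1$ at the origin
and of norm at least $\exp(-n(2m+3\kappa^2\vartheta))$ everywhere. By Cauchy's
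inequality,
$$
\log\|\sigma_{ij}\|_v+i\log|dz_1(\psi_{1,v}'(0))|_v
+j\log|dz_2(\psi_{2,v}'(0))|_v
$$
is at most $\log\sup\|\sigma\|_v$, plus $n(2m+3\kappa^2\vartheta)$ when $v$ is
infinite. Now sum over $v$. Since
$\sum_v\log\|\sigma_{ij}\|_v=-nh_\cM(P,Q)$, the bounds (\ref{small}) and
(\ref{three}) give
\begin{equation}\label{lower}
\tau(\operatorname{div}\sigma)\ge
n\Bigl(\frac{g\gamma^2}{4}-\frac{g\gamma^2}{16}-\frac{5m}{2}-O^*(\kappa)\Bigr)
\ge\frac{ng\gamma^2}{8}.
\end{equation}

\medskip\noindent\emph{Step 3: Dyson's lemma.}
Points of $\Sigma$ may share a coordinate, so we cannot quote \cite{Vo1}; we
adapt the usual argument. In this step intersection numbers are geometric. For a
divisor $Z$ put $a(Z)=Z\cdot(C\times\{x\})$ and $b(Z)=Z\cdot(\{z\}\times X)$. For
$Z=\operatorname{div}\sigma$ we have
$$
a:=a(Z)=n\delta,\qquad b:=b(Z)=n\kappa^2(1+\eta),\qquad
\nu:=Z^2=2n^2\kappa^2\delta\eta .
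$$
Remove from $Z$ all components which are fibers of either projection, and call
the result $Z'$. Put $a'=a(Z')$ and $b'=b(Z')$. Then $Z'^2=\nu-2(ab-a'b')$.

Two curve germs of weighted orders $\tau$ and $\tau'$ have intersection
multiplicity at least $\tau\tau'/(u_1u_2)$. For integral weights this follows by
substituting $z_i^{u_i}$ for $z_i$, and the general case follows by scaling and
continuity. So distinct components $\Gamma,\Gamma'$ of $Z'$ satisfy
$$
\Gamma\cdot\Gamma'\ge\sum_\Sigma\frac{\tau(\Gamma)\tau(\Gamma')}{u_1u_2}.
$$
The derivatives along $C$ of the local equations of $\Gamma$ define a section of
$\cO(\Gamma)\otimes\Omega_C$ on $\Gamma$. It is nonzero because $\Gamma$ is not a
fiber, and it has weighted order at least $\tau(\Gamma)-u_1$. Also
$\tau(\Gamma)\le u_2b(\Gamma)$. Hence
$$
\Gamma^2+(2g_C-2)b(\Gamma)\ge
\sum_\Sigma\frac{\tau(\Gamma)^2}{u_1u_2}-Mb(\Gamma).
$$
Add these inequalities with the multiplicities $n_\Gamma$ of the components, and
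use $\sum n_\Gamma^2b(\Gamma)\le b^2$. Since $b^2=O^*(\kappa^2)\nu$, we obtain
$$
\sum_\Sigma\frac{\tau(Z')^2}{u_1u_2}+2(ab-a'b')\le\nu+(2g_C+M)b^2\le2\nu .
$$

In particular the fibers $C\times\{x\}$ occur in $Z$ with total multiplicity
$b-b'\le\nu/a$, and the fibers $\{z\}\times X$ with total multiplicity
$a-a'\le\nu/b$. The set $\Sigma$ has $k$ second coordinates and at least $M/g$
first coordinates, each taken equally often. Thus the average of $\tau(Z)$ over
$\Sigma$ is at most
$$
\Bigl(\frac{2u_1u_2\nu}{M}\Bigr)^{1/2}+\frac{u_2\nu}{ak}+\frac{gu_1\nu}{bM}.
$$
We have $u_2\nu=16n^2ge$ and $\nu/b\le2n\delta\eta$. So this is at most
$$
ng\gamma^2\left(\Bigl(\frac{32ue}{gM\gamma^4}\Bigr)^{1/2}
+\frac{16e}{k\delta\gamma^2}+\frac{32ue}{gM\gamma^4}\right)
<\frac{ng\gamma^2}{25}
$$
by (\ref{three}). This contradicts (\ref{lower}).
\end{proof}

We will also need to know that the height of a high point is spread evenly over
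the factors of $J$.

\begin{lemma}\label{even}
Let $X$ be $\vartheta$-bounded. Let $\pi\in\operatorname{End}(J)\otimes\R$ be a
Rosati-symmetric idempotent of rank $1$ on the tangent space. Then for all
$Q\in X(\Qb)$,
$$
|\pi Q|^2=|Q|^2/g+O\bigl(\vartheta^2(1+|Q|)\bigr).
$$
\end{lemma}

\begin{proof}
Let $\cB_\pi$ be the pull-back to $X$ of the canonically metrized real line
bundle with height $|\pi x|^2/2$. It has degree $1$, and both $\cB_\pi$ and
$\cB-\cB_\pi$ are nef. So $\cY=\cB_\pi-\cB/g$ has degree $0$, and $\cY^2$ and
$\cY\cdot\omega_0=\cY\cdot\cB/g$ are $O(\vartheta)$. By the Hodge index theorem,
$|\cY\cdot(\cO(Q)-\omega_0)|\le(-\cY^2)^{1/2}|Q|$. Finally $h_\cY(Q)$ differs
from $\cY\cdot\cO(Q)$ by $\sum_v\int G_v(Q,\cdot)\,c_1(\cB_\pi)_v$. This sum is at
most $2g\vartheta$ in absolute value, because $0\le c_1(\cB_\pi)_v\le g\mu_v$ and
$\int|G_v(Q,\cdot)|\,d\mu_v\le2\sup G_v$.
\end{proof}

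\section{Estimates for Shimura curves and Heegner points}

From now on $X=V$, and $J$ is its jacobian. We assume that $D$ is large and that
$\ell$ is as in Theorem \ref{main}. All implied constants, including those in
$D^{o(1)}$, are absolute and effective. We have $2^r=D^{o(1)}$ and
$g\asymp\varpi D$.

There is a surjection $\Pi:J_0(D)\to J$ over $\Q$ which induces an isogeny from
the new quotient, commutes with the Hecke operators prime to $D$, and satisfies
$w_p\Pi=-\Pi w_p$ for $p\mid D$; see \cite{Ri} and \cite[\S1.7]{BD}.

\begin{lemma}\label{bounded}
The curve $V$ is $\vartheta$-bounded for some $\vartheta\le D^{O(1)}$.
\end{lemma}

\begin{proof}
Write $h_F$ for the stable Faltings height. By \cite[Theorem 1.1.1]{Ja} we have
$h_F(J_0(D))\le D^{O(1)}$. The variety $J_0(D)$ is isogenous over $\Q$ to a
product $J\times J'$. By \cite[Th\'eor\`eme 1.4]{GR} the isogeny can be chosen so
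that the logarithm of its degree is polynomially bounded in the dimension and
height of $J_0(D)$. Bost's bound $h_F(J')\ge-O(\dim J')$ then gives
$h_F(J)\le D^{O(1)}$. This bounds $\omega^2$, since
$\omega^2\le12h_F(J)+O(g)$ by \cite[Theorem 4.14]{Yu}.

At a finite place use the residue disc of $Q$ in a regular semistable model. The
admissible metrics on $\omega$ and $\cO(x)$ differ from those of the model by
values of the Green function of the reduction graph \cite{Zh1}, and these are
bounded by the total length of the graph. The curve $V$ has good reduction
outside $D$. At $p\mid D$ the \v Cerednik-Drinfeld graph has $O(D)$ edges, each
of bounded length \cite{Ku}, \cite{JL}. So the finite places contribute
$O(D\log D)$ to $\sum_v\sup G_v$, and also to the difference between the cost and
$h_\omega(Q)$.

At an infinite place $V(\C)$ is the quotient of the upper half plane by a
cocompact group of covolume $O(D)$ with integral traces. By the Margulis lemma
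there is an absolute $\rho>0$ such that translation lengths, and distances
between elliptic fixed points, exceed $10\rho$. Take as charts the quotients of
the discs of radius $\rho$ about the elliptic points. Add the discs of radius
$\rho/100$ about a maximal $\rho/200$-separated set of points at distance at
least $\rho/2$ from the elliptic points.

We get $O(D)$ charts $z$ onto the unit disc. Their transition maps have bounded
derivatives, and the subsets $|z|<3/4$ cover $V(\C)$. Each chart extends to an
embedded disc $|z|<3/2$, so on each chart a holomorphic differential of
$L^2$-norm $1$ is $O(1)\,dz$. For such an atlas Merkl's theorem
\cite[\S3.1 and Appendix]{Ja} says that $\sup G_v$ is at most a constant times the
number of charts. It gives the same bound for $|G_v(x,y)-\log|z(x)-z(y)||$ on
$|z|<3/4$. Hence $\sup G_v=O(D)$, and $\log\|dz\|_v=O(D)$ on $|z|<3/4$. Use the
disc $|z-z(Q)|<1/4$ in a chart with $|z(Q)|<3/4$. Its size is $O(1)$.
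\end{proof}

Let $\cF$ be the set of normalized newforms $f=\sum\lambda_f(n)\sqrt n\,q^n$ of
weight $2$ for $\Gamma_0(D)$. Put $\|f\|^2=\int_{X_0(D)}|f|^2dx\,dy$ and
$Z(s,f)=\sum\lambda_f(n^2)n^{-s}$. By \cite[Lemma 2.5]{ILS} and \cite{HL},
\begin{equation}\label{norm}
\|f\|^2\asymp D\,Z(1,f)\ge D^{1-o(1)} .
\end{equation}
The real Hecke algebra contains a symmetric idempotent $\pi_f$ for each
$f\in\cF$, acting on both $J_0(D)$ and $J$. We write $x_f=\pi_fx$. On the
$f$-component of $J$ the group $W$ acts by the character $\epsilon_f$ with
$\epsilon_f(w_p)=\sqrt p\,\lambda_f(p)$. The sign of the functional equation of
$L(s,f)$ is $-\epsilon_f(w_D)$. We center all $L$-functions at $s=1/2$.

Let $\chi$ be the quadratic character of $K$, let $K_1$ be the Hilbert class
field of $K$, and put
$$
\Lambda=\log D+\frac{L'}{L}(1,\chi).
$$
The Hadamard factorization gives $(L'/L)(1,\chi)\ge-\frac12\log\ell-O(1)$.
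Together with $L(1,\chi)=\pi h/\sqrt\ell$ this shows that
$\frac9{10}\log D\le\Lambda\le D$.

The curve $X_0(D)$ has $2^rh$ Heegner points of discriminant $-\ell$, and
$W\times\operatorname{Gal}(K_1/K)$ permutes them simply transitively. Fix one of
them, $P_0$. Let $y\in J_0(D)(K)$ be the trace of $P_0-\infty$. More generally,
for a character $\theta$ of $\operatorname{Gal}(K_1/K)$ put
$y_\theta=\sum_\sigma\theta(\sigma)^{-1}(P_0^\sigma-\infty)$. The Gross-Zagier
formula \cite[Theorem I.6.3]{GZ} says that
\begin{equation}\label{GZ}
|y_{\theta,f}|^2=c_2\sqrt\ell\;L'(\tfrac12,f/K,\theta)\,\|f\|^{-2}
\end{equation}
with an absolute constant $c_2>0$.

\begin{proposition}\label{moment}
Suppose $w_D\in H$. Let $H^\perp$ be the group of characters of $W$ trivial on
$H$, and let $\cF_H=\{f\in\cF:\epsilon_f\in H^\perp\}$. Then
$$
S:=\sum_{f\in\cF_H}|y_f|^2\asymp2^{-r}\varpi^2\beta h\Lambda,
\qquad\text{where}\quad
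\beta=\sum_{\epsilon\in H^\perp}\prod_{p\mid D}
\Bigl(1-\frac{\epsilon(w_p)}p\Bigr)^{-2}.
$$
\end{proposition}

\begin{proof}
Put $\Omega_f=Z(1,f)^{-1}\prod_{p\mid D}(1-p^{-2})^{-1}$. For $d\mid D$ and
$(n,D)=1$, the Petersson formula for newforms \cite[Corollary 2.10]{ILS}, applied
to $\lambda_f(dn)=d^{-1/2}\epsilon_f(w_d)\lambda_f(n)$, reads
\begin{equation}\label{pet}
\sum_{f\in\cF}\Omega_f\,\epsilon_f(w_d)\lambda_f(n)
=\frac{\varpi D}{12}\,\mathbf 1_{dn=1}
+O\bigl((dn)^{1/4}D^{o(1)}\log2n\bigr).
\end{equation}

For $|\alpha|\le1/\log D$ put
\begin{align*}
\Gamma_D(\alpha,s)&=(\sqrt D/2\pi)^{\alpha+2s}\,\ell^s\,
\Gamma(1+\alpha+s)\Gamma(1+s),\\
\Phi_f(\alpha,s)&=\Gamma_D(\alpha,s)\,L(\tfrac12+\alpha+s,f)\,
L(\tfrac12+s,f\otimes\chi).
\end{align*}
Since $\chi(-D)=-1$, the two $L$-functions have opposite signs, and
$\Phi_f(-\alpha,-s)=-\Phi_f(\alpha,s)$. So $\partial_\alpha\Phi_f(0,s)$ is even
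in $s$, and
$$
L_f:=\partial_\alpha\Phi_f(0,0)=\frac1{\pi i}\int_{\operatorname{Re}s=4/5}
\partial_\alpha\Phi_f(0,s)\,\frac{ds}s .
$$
If $\epsilon_f(w_D)=1$ then $L_f=L'(\frac12,f/K)$. Otherwise
$L(\frac12,f\otimes\chi)=0$ and $L_f=0$.

For a character $\epsilon$ of $W$ put
$$
I(\epsilon)=\frac2{\#H}\sum_{w_d\in H,\ d<\sqrt D}\epsilon(w_d).
$$
Then $(1+\epsilon(w_D))I(\epsilon)$ is twice the characteristic function of
$H^\perp$. Hence
$\sum_{\cF_H}\Omega_fL_f=\sum_\cF\Omega_fI(\epsilon_f)L_f$. The Hecke relations
give
$$
\Phi_f(\alpha,s)=\Psi(\alpha,s;\epsilon_f)\sum_{(n,D)=1}
\frac{\lambda_f(n)}{n^{1/2+s}}\sum_{n_1n_2=n}n_1^{-\alpha}\chi(n_2),
$$
where
$$
\Psi(\alpha,s;\epsilon)=\Gamma_D(\alpha,s)L(1+\alpha+2s,\chi)\prod_{p\mid D}
\frac{1-p^{-1-\alpha-2s}}
{(1-\epsilon(w_p)p^{-1-\alpha-s})(1-\epsilon(w_p)p^{-1-s})}.
$$
For $\operatorname{Re}s\ge0$ the last product has the form
$\sum_{d\mid D}b_d\,\epsilon(w_d)$, with $b_d$ independent of $\epsilon$ and
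$|b_d|\le D^{o(1)}/d$.

Now apply (\ref{pet}) term by term, estimating derivatives in $\alpha$ by
Cauchy's formula. The sum over $n$ of the error terms converges on the line
$\operatorname{Re}s=4/5$. Since $I$ involves only $d<\sqrt D$, the total error is
at most $(D\ell)^{4/5}D^{1/8+o(1)}\ll D^{0.96}$. The main term is
$$
\frac{\varpi D}{12}\,2^{-r}\sum_\epsilon I(\epsilon)\,\frac1{\pi i}
\int_{\operatorname{Re}s=4/5}\partial_\alpha\Psi(0,s;\epsilon)\,\frac{ds}s .
$$
Move the line to $\operatorname{Re}s=-1/4$. The new integral contributes
$O(D^{4/5})$. In the residue at $s=0$ we may replace $I(\epsilon)$ by
$(1+\epsilon(w_D))I(\epsilon)$ with an error of $D^{1/2+o(1)}$, because the added
terms pick out only those $b_d$ with $d>\sqrt D$. Therefore
$$
\sum_{f\in\cF_H}\Omega_fL_f=\frac{\varpi D}{3}\,2^{-r}
\sum_{\epsilon\in H^\perp}\partial_\alpha\Psi(0,0;\epsilon)+O(D^{0.96}).
$$
Here
$$
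\frac{\partial_\alpha\Psi}{\Psi}(0,0;\epsilon)
=\tfrac12\log D+\frac{L'}L(1,\chi)+O(\log\log D)\asymp\Lambda
$$
and $\sum_{H^\perp}\Psi(0,0;\epsilon)=\varpi\beta L(1,\chi)$, a sum of positive
terms. Since $\beta\ge1$ and $L(1,\chi)\ge D^{-1/60}$, the main term exceeds
$D^{0.98}$ and dominates the error. The proposition follows from (\ref{norm}),
(\ref{GZ}) and the class number formula.
\end{proof}

\begin{proposition}\label{modular}
Let $T\in\operatorname{Hom}(J_0(D),J)\otimes\Q$ be nonzero, with adjoint
$T^\dagger$, and suppose $T^\dagger T=\sum_{f\in\cF}t_f\pi_f$. Define $\phi$ on
$C=X_0(D)$ by $\phi(z)=T(z-\infty)$. Put $\cA=\phi^*\Theta$, so that
$\delta=\deg\cA=\sum t_f$. Let $P$ be a Heegner point of discriminant $-\ell$.
Then:\\
{\rm 1.}\hspace*{1em}$\cA^2\ll\delta^2\varpi(\log D)/D$.\\
{\rm 2.}\hspace*{1em}$|\phi P|^2\ll\delta D^{-1/4}$.\\
{\rm 3.}\hspace*{1em}$P$ has a system of discs of cost $O(\Lambda)$ and size
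$O(\delta/D)$.
\end{proposition}

\begin{proof}
For (1) we metrize the cusp by pushing forward the Green function of a disc, as
in the work of Bost and Charles \cite{BC}. Put $\rho=e^{-2\pi/D}$. The disc
$|q|<1$ maps to $C(\C)$, and only $q=0$ maps to $\infty$. Let $\cZ$ be
$\cO(\infty)$ on the Deligne-Rapoport model, with archimedean metric
$$
-\log\|1_\infty\|(z)=\sum_{q\mapsto z}\log^+(\rho/|q|).
$$
This metric is continuous, and its curvature is the image of the Haar measure of
$|q|=\rho$. So $\cZ$ is semipositive at every place. Since $q$ is a parameter at
$\infty$ over $\Z$, we have $h_\cZ(\infty)=\log\rho$. Since $\|1_\infty\|\le1$ at
every place, it follows that $\cZ^2\ge\log\rho=-2\pi/D$.

We compute $\cA\cdot\cZ$ with the section $1_\infty$. We have $h_\cA(\infty)=0$.
At a finite place $\log\|1_\infty\|$ vanishes outside the residue disc of
$\infty$, and $\cA$ has no curvature on that disc. At the infinite place
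$c_1(\cA)=\sum t_f|f|^2dx\,dy/\|f\|^2$. Unfolding gives
\begin{align*}
\cA\cdot\cZ&=\sum_f\frac{t_f}{\|f\|^2}\int_{1/D}^\infty\int_0^1
2\pi\Bigl(y-\frac1D\Bigr)|f|^2\,dx\,dy\\
&=\sum_f\frac{t_f}{8\pi\|f\|^2}\sum_{n\ge1}\frac{\lambda_f(n)^2}{n}\,
e^{-4\pi n/D}.
\end{align*}
With $s_0=1+1/\log D$, the inner sum is
$$
\ll\sum_n\lambda_f(n)^2n^{-s_0}=Z(s_0,f)\,\zeta(s_0)\prod_{p\mid D}(1-p^{-s_0})
\ll Z(s_0,f)\,\varpi\log D .
$$
For real $s\ge1$ we have $Z(s,f)\asymp L(s,\operatorname{sym}^2f)$. As $D$ is
squarefree, $f$ does not have complex multiplication. So
$L(s,\operatorname{sym}^2f)$ has the standard zero-free region with no
exceptional zero \cite[Appendix]{HL}, \cite[Theorem 5.44]{IK}. Its logarithmic
derivative is therefore $O(\log D)$ on $[1,s_0]$, and $Z(s_0,f)\ll Z(1,f)$. By
(\ref{norm}) we get $\cA\cdot\cZ\ll\delta\varpi(\log D)/D$. The Hodge index
theorem for $\cA-\delta\cZ$ gives $\cA^2\le2\delta\,\cA\cdot\cZ-\delta^2\cZ^2$,
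which proves (1).

For (2), the convexity bound gives
$L'(\frac12,f/K,\theta)\le(D\ell)^{1/2+o(1)}$. By (\ref{GZ}) and (\ref{norm}),
$$
|(P-\infty)_f|^2=h^{-2}\sum_\theta|y_{\theta,f}|^2\le\ell D^{-1/2+o(1)} .
$$
Multiply by $t_f$ and sum over $f$.

For (3), let $E$ be the elliptic curve underlying $P$ and let $\omega_E$ be a
nonzero invariant differential. Since $\operatorname{Aut}E=\{\pm1\}$, the
Kodaira-Spencer map takes $\omega_E^{\otimes2}$ to a nonzero cotangent vector
$dz$ at $P$.

At a finite place $E$ has good reduction. Its universal deformation is a family
over the open unit disc, whose tangent vector at the origin pairs with $dz$ to a
number of absolute value $\|\omega_E\|_v^2$. If $v\nmid D$ the level structure
extends over the whole disc, and this defines $\psi_v$. If $v\mid p\mid D$ the
reduction is ordinary, since $p$ splits in $K$. Choose the coordinate $\zeta$ so
that $1+\zeta$ is the Serre-Tate parameter divided by that of $E$. On the disc
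$|\zeta|_v<|p|_v^2$ the function $1+\zeta$ has an analytic $p$-th root, so the
$p$-torsion is constant there. We use this smaller disc.

At an infinite place use the hyperbolic disc of radius $1/D$ about a point $\tau$
of the upper half plane above $P$. Then
$|dz(\psi_v'(0))|_v\asymp\|\omega_E\|_v^2/D$. The total cost is therefore
$2h_F(E)+3\log D+O(1)$. By the Chowla-Selberg formula,
$$
2h_F(E)=\tfrac12\log\ell+\frac{L'}L(1,\chi)+O(1),
$$
so the cost is $O(\Lambda)$.

It remains to bound the size. The point $\tau$ is equivalent under
$\operatorname{SL}_2(\Z)$ to a reduced point of imaginary part at most
$\sqrt\ell/2$. So the disc of radius $\ell^{-1/2}$ about $\tau$ maps to $C(\C)$
with bounded multiplicity. By the mean value inequality,
$\operatorname{Im}(\tau')|f(\tau')|\ll\sqrt\ell\,\|f\|$ for $\tau'$ within
distance $1/D$ of $\tau$. The size is a constant multiple of the supremum of
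$\sum t_f|\int_\tau^{\tau'}f|^2/\|f\|^2$, which is $O(\delta\ell/D^2)$.
\end{proof}

\section{Proof of Theorem \ref{main}}

If $c$ is large then (\ref{hyp}) forces $D$ to be large, so Section 2 applies.
Enlarging $H$ preserves the hypothesis on $Q$. If $\varpi^{-2}\ge ch$ we replace
$H$ by $W$, and then $\beta=\varpi^{-2}$. Otherwise we replace $H$ by
$\langle H,w_D\rangle$. In that case we use $\beta\ge[W:H]$, which follows on
expanding the product in the definition of $\beta$ and summing over $H^\perp$.
We always have $\beta\le[W:H]\varpi^{-2}$. So in both cases $w_D\in H$ and
\begin{equation}\label{beta}
\beta\ge\frac{\varpi^2\beta^2}{[W:H]}\ge\frac{ch}2 .
\end{equation}

Let $Q\in V(\Qb)$ have rational image in $V/H$, and suppose that $R=|Q|>D^c$. By
Lemmas \ref{even} and \ref{bounded},
\begin{equation}\label{Qf}
|Q_f|^2\ge R^2/2g\qquad\text{for all }f\in\cF .
\end{equation}
Each $w\ne1$ in $W$ acts nontrivially on $J$, so $\epsilon_f(w)=-1$ for some $f$.
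Hence (\ref{Qf}) shows that the points $wQ$ are distinct.

The divisor $\sum_{w\in H}wQ$ is rational over $\Q$. So
$Q_f\in J(\Q)\otimes\R$ for $f\in\cF_H$. If $y_f\ne0$, the theorem of Kolyvagin
and Logachev \cite{KL}, \cite{Ne} says that the simple factor of $J_0(D)$
attached to $f$ has rank over $K$ equal to its dimension. Equivalently, the
$f$-component of $J(K)\otimes\R$ is a line. Thus \emph{$Q_f$ is a real multiple
of $\Pi y_f$ whenever $f\in\cF_H$ and $y_f\ne0$}.

By multiplicity one, $\Pi^\dagger\Pi=\sum c_f\pi_f$ with all $c_f>0$. For real
numbers $x_f$ put $T=\sum x_f\Pi\pi_f$, so that $T^\dagger T=\sum t_f\pi_f$ with
$t_f=c_fx_f^2$. Take $x_f=0$ for $f\notin\cF_H$. For $f\in\cF_H$ choose $|x_f|$ so
that $t_f=|y_f|^2$, and choose the sign so that $\pair{Ty_f}{Q_f}\ge0$. Then
$\sum t_f=S$. By the parallelism just proved and (\ref{Qf}),
$$
\pair{Ty}{Q}=\sum_{f\in\cF_H}|y_f|^2\,|Q_f|\ge\frac{SR}{\sqrt{2g}} .
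$$

Let $W^+$ be the group of those $w_d$ for which $d$ has an even number of prime
factors. Put
$$
\Sigma=\bigl\{(wP_0^\sigma,\;ww'Q):\ w\in W^+,\ w'\in H,\
\sigma\in\operatorname{Gal}(K_1/K)\bigr\}\subset X_0(D)\times V .
$$
This set has $M=2^{r-1}h\,\#H$ elements. Its number $k$ of second coordinates
satisfies $2^{r-1}\le k\le2^r\le g$. For each projection its nonempty fibers have
equal cardinality, and all second coordinates have norm $R$.

The elements of $W^+$ commute with $T$ and preserve the height pairing.
Differences of cusps are torsion. The components $Q_f$ with $f\in\cF_H$ are fixed
by $H$ and by Galois. Hence for every $(P,Q')\in\Sigma$,
$$
\pair{T(P-\infty)}{Q'}=\frac1h\pair{Ty}{Q}\ge\frac{SR}{h\sqrt{2g}} .
$$
The rational Hecke algebra is dense in the real one. After a small change of the
$x_f$ we may therefore assume that $T\in\operatorname{Hom}(J_0(D),J)\otimes\Q$,
that $S/2\le\delta\le2S$, and that $\phi(z)=T(z-\infty)$ satisfies
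$$
\pair{\phi P}{Q'}\ge\gamma R\quad\text{on }\Sigma,\qquad\text{where}\quad
\gamma=\frac{S}{2h\sqrt g}.
$$

We now check (\ref{three}). By Proposition \ref{modular} we may take
$$
e=c_3S^2\varpi(\log D)/D,\qquad u=c_3\Lambda,\qquad m=c_3SD^{-1/4}
$$
with $c_3$ absolute. Use Proposition \ref{moment}, together with
$g\asymp\varpi D$, $\Lambda\gg\log D$ and $h\le\ell$. We obtain
\begin{align*}
\frac{g\gamma^2}{m}&\gg\frac{SD^{1/4}}{h^2}\ge D^{1/5},\\
\frac{k\delta\gamma^2}{e}&\gg\frac{2^rS}{h^2\varpi^2\log D}\gg\frac\beta h,\\
\frac{gM\gamma^4}{ue}&\gg\frac{2^r\,\#H\;S^2}{h^3\varpi^2\Lambda\log D}
\gg\frac{\varpi^2\beta^2}{[W:H]\,h}.
\end{align*}
The implied constants do not depend on $c$. By (\ref{beta}), the inequalities
(\ref{three}) hold once $c$ is large.

Finally, $S$ lies between two fixed powers of $D$. So $g_C$, $M$,
$\delta^{\pm1}$, $e^{\pm1}$ and $\gamma^{\pm1}$ are at most $D^{O(1)}$, and $V$ is
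$D^{O(1)}$-bounded by Lemma \ref{bounded}. Theorem \ref{vojta} gives
$R\le D^{O(1)}$ with an exponent independent of $c$. For large $c$ this
contradicts $R>D^c$, and Theorem \ref{main} is proved.\qed

\medskip
It remains to prove Corollary \ref{cor}. For (1) take $\ell=7$, so that $h=1$.
The primes split in $K$ are those congruent to $1$, $2$ or $4$ modulo $7$, and
the sum of their reciprocals diverges. So there is a product $D_0\ge7^{30}$ of
distinct such primes with $\prod_{p\mid D_0}(1-1/p)^{-2}\ge c$. The second
condition in (\ref{hyp}) then holds for every $D$ as in (1).

For (2), note that $\varpi\ge1/(r+1)$, $D\ge r!$ and $h\le\sqrt\ell\log\ell$. Let
$r$ be large, $\#H\le8$ and $\ell\le3^r$. Then $\ell\le D^{1/30}$, and the first
condition in (\ref{hyp}) holds because $\sqrt3<2$. So we only need one prime
$\ell\equiv3\bmod4$ in $[7,3^r]$ modulo which all prime factors of $D$ are nonzero
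squares. The number $n$ of candidates for $\ell$ is $\gg3^r/r$.

Fix $r$ and order the discriminants by size. By the prime number theorem for
arithmetic progressions, the $r$ prime factors of $D$ are asymptotically
independent and equidistributed among the units modulo the product of these $n$
primes. So the proportion of $D$ for which no $\ell$ works is $(1-2^{-r})^n$. This
is less than $\exp(-(4/3)^r)$ for large $r$.

For (3), let $A/\Q$ be such a surface. Identify $\operatorname{End}(A_{\Qb})$ with
the maximal order $\cO_B$, and let $Q\in V(\Qb)$ be the resulting point. The
Galois group acts on $\cO_B$ through a finite subgroup of
$\operatorname{Aut}(\cO_B)\subset\operatorname{PGL}_2(\R)$, which is cyclic or
dihedral. Its image $H$ in $W=\operatorname{Out}(\cO_B)$ therefore has order at
most $4$. Every conjugate of $Q$ lies in $HQ$. So $Q$ has rational image in $V/H$,
and (1) or (2) applies.

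\end{document}
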